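\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[linktocpage=true]{hyperref}
\usepackage{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\Rb}{\overline R}
\newcommand{\Xb}{\overline X}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HT}{\operatorname{HT}}
\newcommand{\HTlog}{\operatorname{HTlog}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

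\begin{document}

\title{Generalized representations of affinoid curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every pro-\'etale vector bundle on a connected smooth affinoid curve over $\mathbb C_p$ comes from a continuous representation of the \'etale fundamental group. There is no hypothesis of smallness, stability or good reduction. This answers, for affinoid curves and in every rank, the analogue of Faltings' question on the essential image in the $p$-adic Simpson correspondence. We also show that the primitive comparison map of an affinoid curve is almost surjective in degree one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be any prime and let $C=\mathbb C_p$, with ring of integers $\OO_C$. If $X$ is a connected rigid space over $C$, a continuous representation $\rho:\pi_1(X)\to\GL_r(C)$ of its \'etale fundamental group defines, by descent from the universal pro-finite \'etale cover, a finite locally free $\widehat\OO$-module $V_\rho$ on $X_{\proet}$. Arbitrary finite locally free $\widehat\OO$-modules are called pro-\'etale vector bundles. They are the generalized representations of Faltings.

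In this article we show that on an affinoid curve every generalized representation is a genuine one.

\begin{thm}\label{main}
Let $X$ be a connected smooth affinoid curve over $C$, and let $V$ be a pro-\'etale vector bundle of rank $r$ on $X$. Then $V\simeq V_\rho$ for a continuous representation $\rho:\pi_1(X)\to\GL_r(\OO_C)$.
\end{thm}

Let us place this among earlier results. On a smooth proper space, the $p$-adic Simpson correspondence of Faltings \cite{Fal} and Heuer \cite{Heu25} identifies pro-\'etale vector bundles with Higgs bundles. It does not say which of them come from representations. This question was raised in \cite[\S5]{Fal}; see also \cite[\S1.1]{Heu25}. For proper curves, Deninger and Werner \cite{DW} constructed representations from bundles with potentially strongly semistable reduction of degree zero, and Xu \cite{Xu} described the essential image by a condition of this kind. Such conditions are hard to verify. They are understood for line bundles, and Xu and Zhu \cite{XZ} recently treated semistable Higgs bundles of rank two and degree zero with nonzero nilpotent Higgs field, for a suitable lift of the curve.

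Beyond the proper case, pro-\'etale line bundles on affinoid and Stein spaces were studied by Heuer \cite{Heu22} and by Ertl, Gilles and Nizio{\l} \cite{EGN}. In higher rank, the local correspondence of \cite{Fal} concerns small objects. Shao \cite{Shao} showed how restrictive smallness is on an open variety: small torsors always extend to a logarithmic compactification. Theorem \ref{main} applies to all objects, and so it has the following consequence.

\begin{cor}\label{higgs}
Let $Z$ be a connected smooth projective curve over $C$, and fix a $p$-adic Simpson correspondence for $Z$ as in \cite[Theorem 1.1]{Heu25}. Let $(E,\theta)$ be any Higgs bundle on $Z$, of any degree and semistable or not. Then the corresponding pro-\'etale vector bundle comes from a representation on each connected affinoid open subspace of $Z$, for instance on the complement of an arbitrarily small open disc.
\end{cor}

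\begin{rem}
The complex model for Theorem \ref{main} is Donaldson's solution of the Dirichlet problem \cite{Don}, where a boundary removes the need for stability. In the $p$-adic setting the ground field matters: the theorem fails over some larger algebraically closed fields. It also fails in dimension two. See Proposition \ref{sharp}.
\end{rem}

\begin{rem}
The functor $\rho\mapsto V_\rho$ is not full on an affinoid, and our $\rho$ depends on choices. We do not address Faltings' question for proper curves, and on a Stein curve we only obtain a representation on each member of an affinoid exhaustion.
\end{rem}

The proof has two parts. The first produces a representation over a finite field which agrees with $V$ modulo a small power of $p$ (Theorem \ref{modp}). We push $V$ forward to a disc, where invariant lattices can be made free because reflexive modules on a regular surface are locally free. After tilting, this gives one free lattice at each level of the Frobenius tower. Once rescaled by Frobenius and restricted to a slightly smaller disc, these lattices have only finitely many reductions, so two of them nearly coincide. This coincidence supplies a Frobenius structure. The use of the pigeonhole principle to obtain periodicity goes back to Lange and Stuhler \cite{LS}, and appears in \cite{DW} and in the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ}. In those works finiteness comes from semistability, whereas here it comes from overconvergence.

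The second part lifts this representation by successive approximation. For proper curves, the corresponding statement is the openness of the locus of representations, proved by Heuer and Xu \cite{HX}. The primitive comparison theorem \cite[Theorem 5.1]{Sch13} is false for affinoids, but the following part of it survives.

\begin{thm}\label{primitive}
Let $X$ be a connected smooth affinoid curve over $C$, and let $\mathbb L$ be an $\F_p$-local system on $X$. Then the natural map
$$H^1_{\et}(X,\mathbb L)\otimes_{\F_p}\OO_C/p\longrightarrow H^1_v(X,\mathbb L\otimes_{\F_p}\OO^+/p)$$
is almost surjective.
\end{thm}

\subsection*{Notation and conventions}
Almost mathematics refers to the maximal ideal of $\OO_C$. Fix $t\in C^\flat$ with $t^\sharp=p$, and put $p^s=(t^s)^\sharp$. All such exponents $s$ lie in $\Z[1/p]$. For a perfectoid $C$-algebra $B$ and $0<s\leq1$, we identify $B^\circ/p^s$ with $B^{\flat\circ}/t^s$. Congruences between elements of $B^\circ$ and $B^{\flat\circ}$ are meant in this ring, which contains $\overline\F_p$.

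We write $|\cdot|$ for spectral norms. The norm of a matrix is the largest norm of an entry. For a finite \'etale map $B\to B'$, let $\Delta_{B'/B}\in B'\otimes_BB'$ be the diagonal idempotent. If $d\Delta_{B'/B}=\sum_i u_i\otimes v_i$ with $d\in B$, then
\begin{equation}\label{trace}
\sum_i u_iv_i=d,\qquad dx=\sum_i u_i\Tr(v_ix)\quad(x\in B').
\end{equation}
We use the following known results.
\begin{enumerate}
\item[(a)] If $B$ is perfectoid, its finite \'etale algebras $B'$ are perfectoid and correspond to those of $B^\flat$. For every $\delta>0$, the element $p^\delta\Delta_{B'/B}$ comes from $B'^\circ\otimes B'^\circ$. In particular, Galois descent holds almost for $B^\circ/p^s\to B'^\circ/p^s$ when $B'/B$ is Galois \cite[Theorem 7.9]{Sch12}.
\item[(b)] Pro-\'etale vector bundles and $v$-vector bundles are the same. On an affinoid perfectoid space they are finite projective modules \cite[Theorem 3.5.8]{KL2}.
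\item[(c)] A filtered colimit of Banach rings along norm-nonincreasing maps has the same finite \'etale algebras as its completion \cite[Proposition 2.6.8]{KL1}.
\item[(d)] A finite projective module of constant rank over a perfect $\F_q$-algebra, with a bijection that is semilinear for the $q$-power map, has a basis of fixed vectors after a finite \'etale cover \cite[Proposition 4.1.1]{Katz}, \cite[\S3.2]{KL1}.
\end{enumerate}

\section{The proof of Theorem \ref{main} modulo a small power of \texorpdfstring{$p$}{p}}

We first turn pro-\'etale vector bundles into modules with an action of a procyclic group. Since a single operator satisfies no relations, we will be free to lift and to approximate it.

\subsection{Kummer towers}\label{towers}

Let $\B=\Spa(C\langle T\rangle,\OO_C\langle T\rangle)$, and let $X$ be a connected smooth affinoid curve over $C$. The next lemma is Belyi's argument \cite{Bel}, carried out on the disc.

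\begin{lem}\label{belyi}
There is a finite morphism $f:X\to\B$ which is \'etale over $\B-\{0\}$.
\end{lem}

\begin{proof}
Noether normalization gives a finite map $g:X\to\B$. Let $x_1,\dots,x_k$ be the zeros of $dg$. Choose $h_i\in\OO(X)$ such that $h_i-\delta_{ij}$ vanishes at $x_j$ to higher order than $dg$, for all $j$. Then $dh_i=w_i\,dg$ with $w_i\in\OO(X)$. For small $c_i\in C$, the map $g+\sum c_ih_i$ is still finite, and its differential $(1+\sum c_iw_i)dg$ has the same zeros. As $\overline\Q_p$ is dense in $C$, we may therefore assume that the critical values of $g$ lie in a finite nonempty set $\Sigma\subset\overline\Z_p$ which is stable under $\operatorname{Gal}(\overline\Q_p/\Q_p)$.

Suppose that $n>0$ elements of $\Sigma$ are not in $\Z_p$, and let $u\in\Z_p[T]$ be the monic polynomial with these roots. It defines a finite map $\B\to\B$. The critical values of $u\circ g$ lie in $u(\Sigma)\cup u(\{x\in\OO_C:u'(x)=0\})$. This set is Galois stable and has at most $n-1$ elements outside $\Z_p$. By induction we may assume that $\Sigma\subset\Z_p$.

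Now put $u=\prod_{b\in\Sigma}(T-b)$, so that $1/u=\sum_b u'(b)^{-1}/(T-b)$. Choose $j\geq0$ with $p^j/u'(b)\in\Z_p$ for all $b$, and positive integers $n_b\equiv p^j/u'(b)\pmod{p^{j+1}}$. For $h=\prod_b(T-b)^{n_b}$, the polynomial $uh'/h$ is congruent to $p^j$ modulo $p^{j+1}$, so it has no zero on $\B$. Take $f=h\circ g$.
\end{proof}

Choose $m$ prime to $p$ such that all ramification indices of $f$ divide $mp^n$ for large $n$. Put $z=T^{1/m}$ and $R_n=C\langle z^{1/p^n}\rangle$. The completion $R$ of $\bigcup_nR_n$ is perfectoid, and $\Gamma_0=\lim_n\mu_{mp^n}$ acts on it. Choose a universal ind-finite \'etale cover of $\bigcup_nR_n$. Let $\Pi_0$ be its Galois group over $C\langle T\rangle$, and let $\Rb$ be its completion. By (a) and (c), $\Rb$ is perfectoid, both $\Rb$ and $\Rb^\flat$ are connected and simply connected, and $\Pi_0$ is an extension of $\Gamma_0$ by $\pi_1(R)$.

Abhyankar's lemma embeds $\OO(X)$ in this cover. Let $\Pi_X\subset\Pi_0$ be the open subgroup fixing $\OO(X)$. More generally, for any open subgroup $\Pi\subset\Pi_0$ we put
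$$H=\Pi\cap\pi_1(R),\qquad\Gamma=\Pi/H\subset\Gamma_0,\qquad A=\Rb^H.$$
Thus $A$ is a connected finite \'etale $R$-algebra, and $\Gamma\simeq\Z/m_\Gamma\times\Z_p$ for a divisor $m_\Gamma$ of $m$. Fix a topological generator $\gamma$ of $\Gamma$.

Let $M$ be a finite projective $A$-module of rank $r$ with a continuous semilinear action of $\Gamma$. Then $\Pi$ acts on $\overline M=M\otimes_A\Rb$. In any basis of $\overline M$, this action is given by a continuous cocycle $c:\Pi\to\GL_r(\Rb)$. This section proves the following theorem.

\begin{thm}\label{modp}
There are $0<\epsilon\leq1$, a finite field $\F_q$, a continuous homomorphism $\bar\rho:\Pi\to\GL_r(\F_q)$, and a basis of $\overline M$ whose cocycle takes values in $\GL_r(\Rb^\circ)$ and is congruent to $\bar\rho$ modulo $p^\epsilon$.
\end{thm}

We will use the following criterion for continuity.

\begin{lem}\label{continuity}
Let $B$ be one of $R,A,R^\flat,A^\flat$. Let $G\in\GL_N(B^\circ)$, and put $G_n=G\gamma(G)\cdots\gamma^{n-1}(G)$. Then $\gamma^n\mapsto G_n$ extends to a continuous cocycle on $\Gamma$ if and only if $|G_{m_\Gamma p^j}-1|<1$ for some $j$.
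\end{lem}

\begin{proof}
The condition is clearly necessary. If it holds for $j$, the cocycle relation shows that it holds for all larger $j$. Given $\nu>0$, take $n=m_\Gamma p^j$ so large that also $|\gamma^n(G)-G|\leq\nu$. Then $|G_{np^i}-G_n^{p^i}|\leq\nu$ for all $i$, and $G_n^{p^i}\to1$. Hence $G_{m_\Gamma p^j}\to1$ as $j\to\infty$. Since $|G_{a+kn}-G_a|\leq|G_n-1|$ for all $a,k,n\geq0$, the cocycle is uniformly continuous.
\end{proof}

\subsection{Free lattices}

Let $K$ be a complete discretely valued field with uniformizer $\pi$. The ring $\OO_K\langle y\rangle$ is regular of dimension two, so its finitely generated reflexive modules are projective. They are in fact \emph{free}, because the ring is $\pi$-adically complete and its reduction is a principal ideal domain. Recall that kernels of maps between reflexive modules are reflexive, and so are finite intersections of reflexive submodules of a torsion-free module.

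\begin{lem}\label{free}
For $B_1,\dots,B_k\in M_N(R)$, the $R^\circ$-module
$$\{x\in(R^\circ)^N:B_ix\in(R^\circ)^N\text{ for all }i\}$$
is free of rank $N$.
\end{lem}

\begin{proof}
Adding integral matrices to the $B_i$ does not change the module. We may thus assume that their entries lie in $K\langle y\rangle$, where $K/\Q_p$ is finite and $y=z^{1/p^n}$. For large $j$, the module is the kernel of the map of finite free $R^\circ$-modules
$$(x,x_1,\dots,x_k)\longmapsto(p^jB_ix-p^jx_i)_i.$$
This map is defined over $\OO_K\langle y\rangle$, where its kernel is reflexive, hence free. Finally, $R^\circ$ is flat over $\OO_K\langle y\rangle$, since it is $\pi$-adically complete and $\pi$-torsion-free, and $R^\circ/\pi$ is free over $(\OO_K/\pi)[y]$.
\end{proof}

\begin{prop}\label{presentation}
For every $\eta>0$, there are a continuous cocycle $g\mapsto G_g$ from $\Gamma$ to some $\GL_N(A^\circ)$ and an idempotent $e\in M_N(A)$ such that
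$$G_g\,g(e)=eG_g,\qquad|e|<|p|^{-\eta},$$
and $M$ is isomorphic to $eA^N$ with the action $x\mapsto G_g\,g(x)$.
\end{prop}

\begin{proof}
Choose $0<\delta<\eta/2$ and write $p^\delta\Delta_{A/R}=\sum u_i\otimes v_i$ with $u_i,v_i\in A^\circ$. By \eqref{trace}, we have $p^\delta A^\circ\subset\sum R^\circ u_i$.

An idempotent matrix over $R$ is conjugate to one over some principal ideal domain $R_n$. Hence $M$ is free over $R$, say of rank $N$. Let $\Lambda^0$ be the $R^\circ$-span of a basis, and set
$$\Lambda^1=\{x\in\Lambda^0:u_ix\in\Lambda^0\text{ for all }i\},\qquad\Lambda=\bigcap_{g\in\Gamma}g\Lambda^1.$$
By Lemma \ref{free}, $\Lambda^1$ is free. Its stabilizer in $\Gamma$ is open, so the intersection is finite, and the same lemma shows that $\Lambda$ is free. For $a\in A^\circ$, both $p^\delta a$ and $p^\delta au_i$ lie in $\sum R^\circ u_j$. Therefore $p^\delta A^\circ$ preserves $\Lambda^1$, and then also $\Lambda$.

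A basis of $\Lambda$ identifies $A\otimes_RM$ with $A^N$, and the diagonal action of $\Gamma$ is given by an integral cocycle. Let $e$ be the action of $\Delta_{A/R}$ on $A\otimes_RM$. It commutes with $\Gamma$, its image is isomorphic to $M$, and $|e|\leq|p|^{-2\delta}$.
\end{proof}

From now on, put $\kappa=1/p$ and $\eta=1/p^4$. Then $4\eta<\kappa\leq1-4\eta$. Fix $e$ and $G_g$ as in the proposition.

\subsection{Passage to characteristic \texorpdfstring{$p$}{p}}

We write $R^\flat=C^\flat\langle z^{1/p^\infty}\rangle$, using the same letter for the tilted coordinate. Then $\gamma(z)=\omega z$ for some $\omega\in C^\flat$ with $0<|\omega^m-1|<1$. The finite extensions of the local field $K_0=\F_p((\omega^m-1))$ have dense union in $C^\flat$.

\begin{defn}
A \emph{model} is a pair of subrings $P\subset R^\flat$ and $S\subset A^\flat$, both mapped onto themselves by $\gamma$, of the following form:
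\begin{enumerate}
\item $P=K\langle y\rangle$, where $K/K_0$ is finite and $y=\lambda z^{1/p^n}$ for some $n\geq0$ and some $\lambda\in K$ with $0<|\lambda|<1$;
\item $S$ is a finite \'etale $P$-algebra with $S\otimes_PR^\flat=A^\flat$.
\end{enumerate}
We write $|\cdot|_S$ for the spectral norm of the affinoid $K$-algebra $S$.
\end{defn}

Thus a model lives on a disc of radius greater than one. The rings $P$ form a directed system with completed colimit $R^\flat$, so models exist by (c). From one model we get others by enlarging $K$, by increasing $|\lambda|$, and by taking $p$-th roots; note that $S^{1/p}=S\otimes_PP^{1/p}$. The union of these models is dense in $A^\flat$. For $s\in S$, the norm $|s|_S$ tends to $|s|$ as $|\lambda|\to1$, since both norms are computed from the characteristic polynomial of $s$.

\begin{lem}\label{tilt}
There are a continuous cocycle $g\mapsto G^\flat_g\in\GL_N(A^{\flat\circ})$ and an idempotent $e^\flat\in M_N(A^\flat)$ such that $G_g^\flat\,g(e^\flat)=e^\flat G_g^\flat$ and
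$$G_g^\flat\equiv G_g,\qquad t^\eta e^\flat\equiv p^\eta e\pmod{p^\kappa}.$$
Moreover, $e^\flat$ and $G_\gamma^\flat$ have entries in a model, and $|e^\flat|<|t|^{-\eta}$.
\end{lem}

\begin{proof}
By density, there are matrices $e_0$ and $J$ over a model with $t^\eta e_0\equiv p^\eta e$ and $J\equiv G_\gamma$ modulo $p$. Put $u=e_0^2-e_0$. Then
$$|u|\leq|t|^{1-2\eta},\qquad|J\gamma(e_0)-e_0J|\leq|t|^{1-\eta}.$$
After changing the model, we have $|u|_S<1$. The series $h(U)=((1+4U)^{-1/2}-1)/2$ lies in $U\Z[[U]]$, and $e^\flat=e_0+(2e_0-1)h(u)$ is an idempotent over $S$ with $|e^\flat-e_0|\leq|t|^{1-3\eta}$. Define
\begin{align*}
G^\flat_\gamma&=e^\flat J\gamma(e^\flat)+(1-e^\flat)J(1-\gamma(e^\flat))\\
&=J+(2e^\flat-1)(J\gamma(e^\flat)-e^\flat J).
\end{align*}
The first expression gives $G^\flat_\gamma\gamma(e^\flat)=e^\flat G^\flat_\gamma$, and the second gives $|G^\flat_\gamma-J|\leq|t|^{1-4\eta}$. Thus $G_\gamma^\flat\equiv G_\gamma$ modulo $p^\kappa$. By Lemma \ref{continuity}, $G_\gamma^\flat$ extends to a continuous cocycle. The required relations hold for the powers of $\gamma$, and hence on $\Gamma$. The bound on $e^\flat$ follows from $|p^\eta e|<1$.
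\end{proof}

\subsection{The key step: recurrence under Frobenius}

We regard $G_g$ and $G_g^\flat$ as cocycles on $\Pi$.

\begin{prop}\label{key}
Let $r'$ be the rank of $e^\flat$. There are matrices $F^\flat$ and $E^\flat$ over $\Rb^\flat$, of sizes $N\times r'$ and $r'\times N$ and of norm at most $|t|^{-\eta}$, and a continuous homomorphism $\bar\rho:\Pi\to\GL_{r'}(\F_q)$ for some $q$, such that
$$E^\flat F^\flat=1,\qquad F^\flat E^\flat=e^\flat,\qquad\sup_{g\in\Pi}|E^\flat G_g^\flat\,g(F^\flat)-\bar\rho(g)|<1.$$
\end{prop}

\begin{proof}
Let $\Gamma$ act on $(A^\flat)^N$ through the cocycle $G^\flat$, and put $D=e^\flat(A^\flat)^N$. Let $w_1,\dots,w_N\in D$ be the columns of $e^\flat$.

\emph{Step 1: a sequence of free lattices.} Choose $h\geq1$ with $|G^\flat_{\gamma^h}-1|<1$. We can choose the model so that
\begin{equation}\label{modelbounds}
|G^\flat_{\gamma^h}-1|_S<1,\qquad|\gamma^iw_k|_S<|t|^{-\eta}\quad(0\leq i<h,\ 1\leq k\leq N),
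\end{equation}
because these strict inequalities hold in $A^\flat$. In particular $G_\gamma^\flat\in\GL_N(S)$. Write $d\Delta_{S/P}=\sum_i u_i\otimes v_i$, with $u_i,v_i\in S^\circ$ and with $d\in K$ satisfying $0<|d|<1$. We denote the $p^n$-th roots of $P,S,d,u_i,v_i$ by $P_n,S_n,d_n,u_{i,n},v_{i,n}$. Set
$$\Lambda_n=e^\flat S_n^N\cap\bigcap_{0\leq i<h}\gamma^{-i}\bigl((S_n^\circ)^N\bigr).$$
This is an $S_n^\circ$-module, and $\gamma\Lambda_n=\Lambda_n$ by \eqref{modelbounds}. The ring $S_n^\circ$ is the integral closure of $P_n^\circ$ in $S_n$, so it is finite and reflexive over $P_n^\circ$. It follows that $\Lambda_n$ is reflexive, and hence free, over $P_n^\circ$. Choose a basis of each $\Lambda_n$. It is also an $R^\flat$-basis of $D$. Let $\|\cdot\|_n$ denote the maximum norm on $D$ in this basis, as well as the associated operator norm.

For $b\geq a$, formula \eqref{trace} gives $d_aS_b^\circ\subset S_a^\circ\otimes_{P_a^\circ}P_b^\circ\subset S_b^\circ$. As $P_b^\circ$ is free over $P_a^\circ$, base change commutes with the intersection defining $\Lambda_a$. Therefore $d_a\Lambda_b\subset\Lambda_a\otimes_{P_a^\circ}P_b^\circ\subset\Lambda_b$, and so
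\begin{equation}\label{compare}
\|x\|_b\leq\|x\|_a\leq|d_a|^{-1}\|x\|_b.
\end{equation}
The constant here does not depend on $b$.

\emph{Step 2: an approximate Frobenius structure.} Take the matrices of $\gamma$ and of the finitely many $v_{i,n}$ in the basis of $\Lambda_n$, and raise their entries to the power $p^n$. This gives a tuple of matrices over $P^\circ=\OO_K\langle y\rangle$, of size independent of $n$. The image of $P^\circ$ in $R^{\flat\circ}/d^4$ is \emph{finite}, because $\OO_K/d^4$ is finite and $y$ is topologically nilpotent in $R^\flat$. Hence infinitely many $n$ give the same tuple modulo $d^4$. Choose two of them, $a<b$. By \eqref{modelbounds}, we can take $a$ so large that
\begin{equation}\label{large}
|d_a|^{-2}\leq|t|^{-\eta},\qquad\|w_k\|_a\leq|t|^{-\eta}\quad(1\leq k\leq N).
\end{equation}
For the second inequality, note that for large $a$ there is $\tau\in K^{1/p^a}$ with $|\tau|\geq|t|^\eta$ and $\tau w_k\in\Lambda_a$ for all $k$.

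Put $q=p^{b-a}$ and $\nu=|d_a|<1$. Let $\Phi_0:D\to D$ be the bijection which is semilinear for the $q$-power map of $R^\flat$ and sends the basis of $\Lambda_b$ to the basis of $\Lambda_a$. Taking $p^a$-th roots in the congruence between the two tuples gives
$$\|\Phi_0\gamma\Phi_0^{-1}-\gamma\|_a\leq\nu^4,\qquad\|\Phi_0v_{i,b}\Phi_0^{-1}-v_{i,a}\|_a\leq\nu^4.$$
To make $\Phi_0$ semilinear over $A^\flat$, define
$$\Phi=d_a^{-1}\sum_i u_{i,a}\circ\Phi_0\circ v_{i,b}.$$
This is the image of $\Delta=\Delta_{A^\flat/R^\flat}$ under the well-defined map $u\otimes v\mapsto u^q\circ\Phi_0\circ v$. Since $(1\otimes s)\Delta=(s\otimes1)\Delta$, we have $\Phi(sx)=s^q\Phi(x)$ for $s\in A^\flat$. From $\sum u_{i,a}v_{i,a}=d_a$ we obtain $\|\Phi\Phi_0^{-1}-1\|_a\leq\nu^3$. Thus $\Phi$ is bijective, and
\begin{equation}\label{frobenius}
\|\Phi x\|_a=\|x\|_b^q,\qquad\|\Phi\gamma\Phi^{-1}-\gamma\|_a\leq\nu^3.
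\end{equation}

\emph{Step 3: correcting the action.} For a bounded $C^\flat$-linear operator $u$ on $D$, \eqref{compare} and \eqref{frobenius} give
$$\|\Phi u\Phi^{-1}\|_a=\|u\|_b^q\leq(\nu^{-1}\|u\|_a)^q.$$
Put $\gamma_j=\Phi^j\gamma\Phi^{-j}$. Since $q(2+j)\geq4+j$, induction shows that $\|\gamma_{j+1}-\gamma_j\|_a\leq\nu^{3+j}$. The limit $\gamma'=\lim_j\gamma_j$ is $\gamma$-semilinear over $A^\flat$, commutes with $\Phi$, and satisfies $\|\gamma'-\gamma\|_a\leq\nu^3$.

Apply Lemma \ref{continuity} over $R^\flat$, in the basis of $\Lambda_a$. Its condition holds for $\gamma$, and hence for $\gamma'$. We get a second continuous semilinear action $g\mapsto g'$ of $\Gamma$ on $D$. It commutes with $\Phi$, and
\begin{equation}\label{actions}
\|g'-g\|_a\leq\nu^3\qquad\text{for all }g.
\end{equation}

\emph{Step 4: the representation.} Put $\overline D=D\otimes_{A^\flat}\Rb^\flat$. By (d), an $\F_q$-basis $x_1,\dots,x_{r'}$ of $\overline D^{\Phi=1}$ is an $\Rb^\flat$-basis of $\overline D$. The second action of $\Pi$ preserves $\overline D^{\Phi=1}$ and defines a continuous homomorphism $\bar\rho:\Pi\to\GL_{r'}(\F_q)$.

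To estimate this basis, consider $W=D\otimes_{R^\flat}\Rb^\flat$. The norms, the map $\Phi$ and both actions extend to $W$. The relations \eqref{compare}, \eqref{frobenius} and \eqref{actions} remain true, since they amount to statements about matrices. The idempotent $\Delta$ identifies $\overline D$ with a direct summand of $W$, compatibly with $\Phi$ and both actions. Let $\ell_j:W\to\overline D\to\Rb^\flat$ be the coordinate function of $x_j$. From $\Phi x_j=x_j$ and $\ell_j(\Phi x)=\ell_j(x)^q$ we obtain
$$\|x_j\|_a=\|x_j\|_b^q\geq(\nu\|x_j\|_a)^q,\qquad\|\ell_j\|_a=\|\ell_j\|_b^q\geq\|\ell_j\|_a^q.$$
Hence $\|x_j\|_a\leq\nu^{-q/(q-1)}\leq\nu^{-2}$ and $\|\ell_j\|_a\leq1$. By \eqref{actions},
$$|\ell_i(gx_j)-\bar\rho(g)_{ij}|=|\ell_i((g-g')x_j)|\leq\nu.$$

Let $F^\flat$ be the matrix with columns $x_j\in\overline D\subset(\Rb^\flat)^N$, and let $E^\flat=(\ell_j(w_k))_{j,k}$. Then $E^\flat F^\flat=1$, $F^\flat E^\flat=e^\flat$ and $E^\flat G_g^\flat\,g(F^\flat)=(\ell_i(gx_j))_{i,j}$. The map $W\to\overline D\subset(\Rb^\flat)^N$ has norm at most one for $\|\cdot\|_a$, because $\Lambda_a\subset(A^{\flat\circ})^N$. The bounds on $F^\flat$ and $E^\flat$ now follow from \eqref{large}.
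\end{proof}

\subsection{The return to characteristic zero}

\begin{proof}[Proof of Theorem \ref{modp}]
Choose matrices $F$ and $E$ over $\Rb$ with $p^\eta F\equiv t^\eta F^\flat$ and $p^\eta E\equiv t^\eta E^\flat$ modulo $p^\kappa$. Put $U=EeF$. Clearing denominators in the identities of Proposition \ref{key} and using Lemma \ref{tilt}, we find
$$|U-1|\leq|p|^{\kappa-3\eta},\qquad|eFEe-e|\leq|p|^{\kappa-4\eta}<1.$$
The first estimate shows that $eF:\Rb^{r'}\to e\Rb^N=\overline M$ has the left inverse $U^{-1}E$. The second shows that it is surjective. Thus $r'=r$, and the columns of $eF$ form a basis of $\overline M$. Its cocycle is
$$c(g)=U^{-1}EeG_g\,g(F).$$
The matrix $p^{3\eta}EeG_g\,g(F)$ is congruent to $t^{3\eta}E^\flat G_g^\flat\,g(F^\flat)$ modulo $p^\kappa$. Hence $c(g)$ is integral, and it is congruent to $E^\flat G_g^\flat\,g(F^\flat)$ modulo $p^{\kappa-3\eta}$. By Proposition \ref{key}, it is congruent to $\bar\rho(g)$ modulo $p^\epsilon$ for some $\epsilon>0$ independent of $g$.
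\end{proof}

\section{Cohomology of integral structure sheaves for affinoid curves}

We keep the notation of Subsection \ref{towers}. We first show that classes with constant coefficients almost generate the first cohomology of $\Rb^\circ/p$. We then use this to lift the congruence in Theorem \ref{modp}, and finally descend to $X$.

\subsection{Classes fixed by Frobenius}

The next proof combines Tate's decompletion argument with the use of compactness and Frobenius found in \cite[\S5]{Sch13}.

\begin{lem}\label{dense}
Assume that $\Gamma\simeq\Z_p$. The elements $a\in A^\flat$ with $a^p-a\in(\gamma-1)A^\flat$ span a dense $C^\flat$-subspace of $A^\flat$.
\end{lem}

\begin{proof}
Let $Q$ be the quotient of $A^\flat$ by the closure of $(\gamma-1)A^\flat$, with the quotient norm. Frobenius induces a semilinear bijection $\varphi$ of $Q$ with $|\varphi x|=|x|^p$.

Choose a model $(P,S)$ and a basis $(s_i)$ of $S$ over the principal ideal domain $P$. After replacing $z$ and $\omega$ by $p$-power roots, we may assume that $y=\lambda z$. Each element of $A^\flat$ has a unique expansion $\sum c_{i,\alpha}z^\alpha s_i$ with $\alpha\in\Z[1/p]_{\geq0}$. For $1\leq\beta\leq|\lambda|^{-1}$, let $A_\beta$ be the subring defined by $|c_{i,\alpha}|\beta^\alpha\to0$. It is a perfect Banach ring. By \eqref{trace}, its spectral norm $|\cdot|_\beta$ is equivalent to the norm $\max|c_{i,\alpha}|\beta^\alpha$. The union of the $A_\beta$ for $\beta>1$ is dense in $A_1=A^\flat$.

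Put $B=\bigoplus_iC^\flat\langle z\rangle s_i$, so that $A^\flat$ is the completed direct sum of the $\Gamma$-stable spaces $z^\alpha B$ for $0\leq\alpha<1$. Since $\Gamma\simeq\Z_p$, we have $0<|\omega-1|<1$. For $\sigma=\gamma^{p^j}$ with $j$ large, the operator $\sigma-1$ on $B$ therefore has norm $\nu<1$ in the coordinate norm. On $z^\alpha B$ we have
$$(\sigma-1)(z^\alpha x)=z^\alpha\bigl((\omega^{p^j\alpha}-1)x+\omega^{p^j\alpha}(\sigma-1)x\bigr).$$
This map is bijective when $|\omega^{p^j\alpha}-1|>\nu$, which holds when the denominator of $\alpha$ is large. Consequently, for some $n$, deleting all terms with $\alpha\notin p^{-n}\Z$ from an element does not change its class in $Q$.

Fix $\beta>1$. By deleting also the terms with $\alpha$ large, we find a finite-dimensional subspace $U\subset Q$ such that the class of any $x\in A_\beta$ with $|x|_\beta\leq2$ is within distance $1/4$ of $U$. Suppose that $x_1,\dots,x_k\in A_\beta$ have linearly independent classes in $Q$. There is $\mu>0$ with $|\sum c_ix_i|_Q\geq\mu\max|c_i|$ for all $c_i\in C^\flat$. For large $l$, it follows that
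$$|x_i^{1/p^l}|_\beta\leq2,\qquad\Bigl|\sum c_ix_i^{1/p^l}\Bigr|_Q\geq\mu^{1/p^l}\max|c_i|\geq\tfrac12\max|c_i|.$$
The elements of $U$ approximating the $x_i^{1/p^l}$ are then linearly independent, so $k\leq\dim U$. Thus the image of $A_\beta$ in $Q$ is finite-dimensional. As $\varphi$ is bijective on it, (d) shows that it is spanned by fixed vectors.

Hence the elements $a\in A^\flat$ whose class is fixed by $\varphi$ span a dense subspace. For such an element, write $a^p-a=(\gamma-1)u+w$ with $|w|$ arbitrarily small. Then $a'=a+\sum_{i\geq0}w^{p^i}$ is close to $a$ and satisfies $a'^p-a'=(\gamma-1)u$.
\end{proof}

\begin{prop}\label{cohomology}
Let $\Pi\subset\Pi_0$ be open, let $L$ be a finite $\F_p$-representation of $\Pi$, and let $0<s\leq1$. Then
\begin{enumerate}
\item $H^2(\Pi,L)=0$;
\item the map $H^1(\Pi,L)\otimes_{\F_p}\OO_C/p^s\to H^1(\Pi,L\otimes_{\F_p}\Rb^\circ/p^s)$ is almost surjective.
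\end{enumerate}
\end{prop}

\begin{proof}
The group $H=\pi_1(A^\flat)$ has $p$-cohomological dimension at most one by Artin--Schreier theory, and so does $\Gamma$. Hence $H^3(\Pi,L)=0$ for every $L$. By (a), the higher cohomology of $H$ on $L\otimes\Rb^\circ/p^s$ is almost zero, so $H^2(\Pi,L\otimes\Rb^\circ/p^s)$ is almost zero for every $L$. Both assertions therefore pass to quotients of $L$. Every $L$ is a quotient of a sum of copies of $\F_p[\Pi/\Pi']$, for any sufficiently small open subgroup $\Pi'$. By Shapiro's lemma, we may assume that $L=\F_p$ and $\Gamma\simeq\Z_p$.

For (1), the Hochschild--Serre spectral sequence gives
$$H^2(\Pi,\F_p)=A^\flat/\bigl((\varphi-1)A^\flat+(\gamma-1)A^\flat\bigr),$$
where $\varphi$ is Frobenius. Elements of norm less than one vanish in this quotient. If $a$ is as in Lemma \ref{dense} and $c=c'^p-c'\in C^\flat$, then $ca\equiv(\varphi-1)(c'a)$ modulo $(\gamma-1)A^\flat$. Thus the quotient is zero.

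For (2), we identify the coefficients with $\Rb^{\flat\circ}/t^s$. For $a\in A^\flat$, let $\xi_a$ be the continuous additive cocycle on $\Gamma$ with $\xi_a(\gamma)=a$, inflated to $\Pi$. It exists by Lemma \ref{continuity}, applied to $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ after scaling $a$, and its values have norm at most $|a|$. For $x\in\Rb^\flat$, put $\partial x(g)=gx-x$. By (a), inflation from $H^1(\Gamma,A^{\flat\circ}/t^s)$ is an almost isomorphism. It thus suffices to treat the class of $\xi_a$ for $a\in A^{\flat\circ}$.

By Lemma \ref{dense}, after changing $a$ modulo $t$ we have a finite sum $a=\sum c_ia_i$, with $c_i\in C^\flat$ and $a_i^p-a_i=(\gamma-1)u_i$. Choose $x_i\in\Rb^\flat$ with $x_i^p-x_i=u_i$. The cocycle $\chi_i=\xi_{a_i}-\partial x_i$ satisfies $\chi_i^p=\chi_i$, so it lies in $\Hom(\Pi,\F_p)$. We obtain
$$\xi_a=\sum c_i\chi_i+\partial x,\qquad x=\sum c_ix_i.$$

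It remains to remove the denominators of the $c_i$ and of $x$. Let $\tau\in C^\flat$ with $0<|\tau|<1$. For a power $q$ of $p$, solve
$$c_i'^q-c_i'=\tau c_i,\qquad x'^q-x'=\tau x.$$
If $q$ is large, then $|\tau|^q\leq|t|$, and $c_i'$ and $x'$ have norm at most $|\tau|^{-1}$. The cocycle
$$\chi=\sum c_i'\chi_i+\partial x'+\sum_{n\geq0}(\tau\xi_a)^{q^n}$$
satisfies $\chi^q=\chi$, so it lies in $\Hom(\Pi,\F_q)=\Hom(\Pi,\F_p)\otimes\F_q$. Therefore
$$\tau^2\xi_a\equiv\tau\chi-\sum(\tau c_i')\chi_i-\partial(\tau x')\pmod t,$$
where $\tau c_i'$ and $\tau x'$ are integral. As $|\tau|$ can be arbitrarily close to one, this proves (2).
\end{proof}

\subsection{Lifting the representation}

\begin{thm}\label{groupversion}
In the situation of Theorem \ref{modp}, the module $\overline M$ has a basis whose cocycle is a continuous homomorphism $\Pi\to\GL_r(\OO_C)$.
\end{thm}

\begin{proof}
Start with the basis from Theorem \ref{modp}, and choose $\delta>0$ with $3\delta\leq\epsilon$. Suppose that we have a basis whose cocycle $c$ is congruent to $\bar\rho$ modulo $p^{2\delta}$ and takes values in $\GL_r(\OO_C/p^s)$ modulo $p^s$, for some $s\geq3\delta$. We show how to replace $s$ by $s+\delta$.

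The reduction of $c$ modulo $p^s$ is a homomorphism. The obstruction to lifting it to a continuous homomorphism $\rho:\Pi\to\GL_r(\OO_C/p^{s+2\delta})$ lies in $H^2(\Pi,\operatorname{ad}\bar\rho\otimes_{\F_q}\OO_C/p^{2\delta})$. This group vanishes by Proposition \ref{cohomology}(1). Choose such a lift, and write
$$c(g)\equiv(1+p^s\xi(g))\rho(g)\pmod{p^{s+2\delta}}.$$
Then $\xi$ is a cocycle with values in $\operatorname{ad}\bar\rho\otimes_{\F_q}\Rb^\circ/p^{2\delta}$. The tensor product over $\F_q$ is a direct summand of the tensor product over $\F_p$. Hence Proposition \ref{cohomology}(2) gives
$$p^\delta\xi(g)\equiv\xi_0(g)+\bar\rho(g)g(b)\bar\rho(g)^{-1}-b\pmod{p^{2\delta}},$$
with $b\in M_r(\Rb^\circ)$ and with $\xi_0$ taking values in $M_r(\OO_C/p^{2\delta})$. Change the basis by $u=1-p^{s-\delta}b$. Since $2(s-\delta)\geq s+\delta$, the new cocycle satisfies
$$u^{-1}c(g)g(u)\equiv(1+p^{s-\delta}\xi_0(g))\rho(g)\pmod{p^{s+\delta}}.$$
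It therefore has constant entries modulo $p^{s+\delta}$. It is still congruent to $\bar\rho$ modulo $p^{2\delta}$, as $s-\delta\geq2\delta$.

The successive changes of basis converge. The limit cocycle is continuous and has entries in $\OO_C$, on which $\Pi$ acts trivially.
\end{proof}

\subsection{The proof of Theorems \ref{main} and \ref{primitive}}

Take $\Pi=\Pi_X$ and $\Xb=\Spa(\Rb,\Rb^\circ)$. Then $\Xb$ is a limit of finite ramified Galois covers of $X$. The maps $\Xb\to X$ and $\Pi\times\Xb\to\Xb\times_X\Xb$ are quasi-compact and surjective on geometric points, so they are surjections of $v$-sheaves. It follows that $\Pi$-invariant sections over $\Xb$ of a $v$-sheaf on $X$ descend to $X$. For $x\in\Xb(C)$, let $I_x\subset\Pi$ be its stabilizer. These inertia groups topologically generate the kernel of $\Pi\to\pi_1(X)$.

\begin{proof}[Proof of Theorem \ref{main}]
By (b), we may regard $V$ as a $v$-vector bundle. Its sections over $\Spa(A,A^\circ)$ form a finite projective $A$-module $M$ with a continuous semilinear action of $\Gamma$, and $V(\Xb)=\overline M$. Theorem \ref{groupversion} gives a basis of $V(\Xb)$ on which $\Pi$ acts through a continuous homomorphism $\rho:\Pi\to\GL_r(\OO_C)$.

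Since $V$ is defined on $X$, the group $I_x$ acts trivially on the fibre of $V$ at $x$. Thus $\rho(I_x)=1$ for all $x$, and $\rho$ factors through $\pi_1(X)$. Our basis is a $\Pi$-invariant isomorphism from $V_\rho$ to $V$ over $\Xb$, and it descends to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primitive}]
Let $L$ be the representation of $\Pi$ given by $\mathbb L$, and put $\mathcal F=\mathbb L\otimes\OO^+/p$. We work with almost modules. On the affinoid perfectoid space $\Xb$, the sheaf $\mathcal F$ has sections $L\otimes\Rb^\circ/p$ and no higher $v$-cohomology \cite[Proposition 8.8]{Sch17}. Trivializing torsors on $\Xb$ gives a map
$$H^1_v(X,\mathcal F)\longrightarrow H^1(\Pi,L\otimes\Rb^\circ/p),$$
which is injective because invariant sections descend. A class in its image becomes zero after restriction to $I_x$ and evaluation at $x$. By Proposition \ref{cohomology}(2), such a class comes from an element of the kernel of
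$$H^1(\Pi,L)\otimes\OO_C/p\longrightarrow\bigoplus_xH^1(I_x,L)\otimes\OO_C/p.$$
Here $x$ runs through representatives of the finitely many $\Pi$-orbits of points above $T=0$. By inflation and restriction, this kernel is $H^1_{\et}(X,\mathbb L)\otimes\OO_C/p$.
\end{proof}

\section{Applications and discussions}

We record what Theorem \ref{main} gives on other curves, and then examine its hypotheses.

\subsection{Quasi-compact curves and open curves}

Corollary \ref{higgs} follows by applying Theorem \ref{main} to the restriction of the pro-\'etale vector bundle attached to $(E,\theta)$. The theorem also characterizes properness.

\begin{cor}
Let $X$ be a connected smooth curve over $C$ which is quasi-compact and separated. Every pro-\'etale vector bundle on $X$ comes from a representation of $\pi_1(X)$ if and only if $X$ is not proper.
\end{cor}

\begin{proof}
Such a curve is affinoid or projective \cite{FM}. In the first case Theorem \ref{main} applies. In the second case, bundles coming from representations have degree zero \cite[\S5]{Fal}, so an ample line bundle does not come from one.
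\end{proof}

\begin{rem}
Let $U=\bigcup_nU_n$ be a smooth Stein curve, exhausted by connected affinoids. The analytification of a smooth affine curve is an example. Theorem \ref{main} gives a representation of each $\pi_1(U_n)$ for every pro-\'etale vector bundle on $U$, whatever its behaviour at infinity. The residual representation in Proposition \ref{key} depends on the affinoid, and we do not know whether these representations can be chosen compatibly.
\end{rem}

\subsection{The dimension and the ground field}

Both restrictions are already visible in rank one. Trivialize the Tate twist. For a smooth affinoid $X$ over a complete algebraically closed extension of $\Q_p$, there is an isomorphism $\HT:H^1_{\proet}(X,\widehat\OO)\to\Omega^1(X)$. Up to sign, it sends the Kummer class of a unit $u$ to $du/u$ \cite[Proposition 3.23 and Lemma 3.24]{Sch13b}. Heuer \cite[Theorem 1.3]{Heu22} constructs a homomorphism $\HTlog$ from the group of pro-\'etale line bundles to $\Omega^1(X)$, with kernel the analytic Picard group and with $\HTlog\circ\exp=\HT$. The following examples are direct consequences of this theory; for the role of closed forms, compare \cite{EGN}.

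\begin{prop}\label{sharp}
In each of the following cases, there is a pro-\'etale line bundle on $X$ which does not come from a continuous character of $\pi_1(X)$.
\begin{enumerate}
\item $X$ is the two-dimensional torus $\Spa C\langle T_1^{\pm1},T_2^{\pm1}\rangle$.
\item The ground field is a complete algebraically closed extension $C'$ of $C$ whose residue field is not algebraic over $\F_p$, and $X$ is the complement of the residue disc of the origin in an elliptic curve with good reduction.
\end{enumerate}
\end{prop}

\begin{proof}
A continuous character $\chi$ has finite image modulo $p^2$. Hence $\chi^n=\exp\psi$ for some $n\geq1$ and some continuous additive character $\psi$, and $n\HTlog(V_\chi)=\HT(\psi)$.

In (1), the Picard group of $X$ is zero. By Kummer theory, $\psi$ is a uniform limit of linear combinations of Kummer classes of units. The map $\HT$ is bounded on $H^1_{\proet}(X,\widehat\OO^+)$ by \cite[Lemma 5.5]{Sch13}, so $\HT(\psi)$ is closed. On the other hand, the cocycle $\gamma_1\mapsto\exp(p^2T_2)$, $\gamma_2\mapsto1$ on the toric $\Z_p^2$-cover defines a line bundle with $\HTlog$ equal to $\pm p^2T_2\,dT_1/T_1$. This form is not closed.

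In (2), choose $x\in X(C')$ whose reduction $\bar x$ is not torsion. If $\OO(x)\simeq V_\chi$ as pro-\'etale line bundles, then $\HT(\psi)=0$. Thus $\OO(nx)$ is trivial, so $nx$ is the divisor of a function on $X$. Scaling this function to have norm one and reducing it shows that $n\bar x=0$ on the special fibre, a contradiction.
\end{proof}

\end{document}
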